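\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\braket}[2]{\langle #1 , #2\rangle}

\begin{document}

\title[Local topological order and the bulk gap]{Local Topological Order Implies a Bulk Gap for Tensor Network Models in $d$ Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that local topological quantum order (LTQO) implies a spectral gap in the bulk for two classes of frustration-free quantum spin models on $\bZ^d$, for every $d$. The first class consists of the models that admit a tensor network as a ground state, injective or not. The second consists of the models whose local ground state spaces are the ranges of commuting, not necessarily orthogonal, projections. It contains the deformations of the quantum double and string-net models by invertible on-site operators. We require LTQO for boxes and for the exteriors of certain contractible sets, with an error that decays as a power of the distance to the boundary. A gapless example shows that our condition on the power is sharp. Nothing is assumed about the gaps of finite systems, and the models may have gapless edge states.
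\end{abstract}

\maketitle

\section{Introduction}\label{sec:Introduction}

The theory of ground state phases of quantum spin systems starts from the assumption of a spectral gap. For frustration-free models, the stability theorem of Bravyi, Hastings and Michalakis \cite{BHM}, in the form it takes in \cite{MZ,NSY}, has three hypotheses: a gap in the bulk, a polynomial lower bound for the gaps of finite systems, and {\em Local Topological Quantum Order} (LTQO). The last of these says that all ground states of a finite system look alike away from its boundary. It is a property of the ground states alone. For matrix product states, both LTQO and the gap follow from the spectrum of one transfer operator \cite{FNW,CMPS}. In higher dimensions they have had to be proved separately. For the AKLT model on the hexagonal lattice, for instance, the gap rests on computer-assisted estimates \cite{LSW,PW} and LTQO on an unrelated argument \cite{JNY}.

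The Product Vacua with Boundary States (PVBS) of Bachmann, Hamza, Nachtergaele and Young \cite{BHNY} show what stands in the way of deriving one property from the other. These models satisfy LTQO and are gapped in the bulk, yet they have gapless excitations along suitably oriented edges \cite{BHNY,BNY}. The martingale method \cite{N96,KL} and the criterion of \cite{KLP} for tensor networks prove gaps for systems with open boundaries, and finite-size criteria \cite{Knabe,GM} take such gaps as their input. Since LTQO does not control these gaps, an argument based on it has to ignore the edges altogether.

In this work we give such an argument. We show that LTQO implies a bulk gap, in any dimension, for every model that admits a tensor network (PEPS) as a ground state. We prove the same for a class of non-commuting models that allows for anyons. The result is not perturbative, and it needs no injectivity, positivity or numerical input. The form of LTQO we use follows from the one in \cite{BHNY} when that is imposed on all finite sets. It is stronger than the one in \cite{MZ,NSY} as far as shapes are concerned, because it involves some regions other than cubes. It is weaker as far as the rate of decay is concerned.

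Cirac, Michalakis, P\'erez-Garc\'ia and Schuch \cite{CMPS} showed that LTQO, without spectral assumptions, implies decay of correlations and continuity of local expectations under deformations of a PEPS. For classical spin systems, the corresponding passage from weak mixing to a gap of the Glauber dynamics was made in \cite{MO} for attractive systems and in \cite{MOS} for two dimensions. The work closest to our method is that of Kim, Kitaev and Ranard \cite{KKR}. They study channels that extend a patch of a ground state while discarding a small part of it, and relate them to states on immersed regions. For commuting Hamiltonians, and in the absence of errors, they derive the existence of such channels from versions of LTQO. We construct approximate channels of this kind for non-commuting models and use them to bound the spectrum.

The models and the results are described in Section~\ref{sec:Setup}. In Section~\ref{sec:Splice} we attach an extra sheet to the lattice and construct an exact ground state on the resulting branched geometry. LTQO, applied once on each branch, turns this state into an extension channel. In Section~\ref{sec:LowerBound} the channel gives a bound on the angle between local ground state spaces, and this bound gives the gap. Section~\ref{sec:Examples} shows that the decay condition is sharp and that the hypotheses allow both gapless edges and anyons. We discuss stability and the limits of the method in Section~\ref{sec:Discussion}.

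\section{General Setup and Results}\label{sec:Setup}

\subsection{The Models}

We place a copy of $\bC^n$ at each site of $\bZ^d$, $d\geq 1$. For $X\subset\bZ^d$, $\cA_X$ is the $C^*$-algebra of observables supported in $X$, and $\cA=\cA_{\bZ^d}$. For finite $X$, $\cH_X=\bigotimes_{x\in X}\bC^n$. Distances are measured in the maximum norm, and $X^{(l)}$ is the set of sites within distance $l$ of $X$. Intervals are intervals of integers. A {\em box} is a product of $d$ finite non-empty intervals, and $\Lambda_L=[1,L]^d$.

Fix a range $R\geq1$ and put $C_x=x+[0,R]^d$. A model is given by a non-zero $h_0\geq0$ in $\cA_{C_0}$ and its translates $h_x\in\cA_{C_x}$. For finite $\Lambda$ let
\begin{equation}
H_\Lambda=\sum_{x:\,C_x\subset\Lambda}h_x .
\end{equation}
We write $P_\Lambda$ for the orthogonal projection onto $\ker H_\Lambda$, $Q_\Lambda=1-P_\Lambda$, and $\gamma(\Lambda)$ for the smallest non-zero eigenvalue of $H_\Lambda$. Note that $Q_\Lambda\leq Q_{\Lambda'}$ if $\Lambda\subset\Lambda'$. A state $\rho$ on $\cA$ is {\em frustration-free on} a finite or infinite set $\Lambda$ if $\rho(h_x)=0$ whenever $C_x\subset\Lambda$.

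We assume that there is a state $\omega$ that is frustration-free on $\bZ^d$. We denote its GNS Hilbert space and cyclic vector by $\cH$ and $\Omega$, and identify observables with their representatives on $\cH$. The states given by density matrices on $\cH$ form the {\em vacuum sector}. The vectors $\psi=A\Omega$, with $A$ a local observable, are called {\em local vectors}. They form a core for the GNS Hamiltonian $H$, which acts on them by the finite sum $H\psi=\sum_xh_x\psi$. The {\em bulk gap} is
\begin{equation}
\gamma(\bZ^d)=\sup\{\gamma\geq0:\spec(H)\cap(0,\gamma)=\emptyset\}.
\end{equation}

We consider the following two classes of models.

\smallskip
\noindent{\bf Class (T): tensor network models.} Let $t$ be a tensor with one physical index, taking $n$ values, and one virtual index, taking finitely many values, for each of the $2d$ edges at a site. For finite $\Lambda$, let $t_\Lambda$ be the tensor obtained by placing $t$ at each site of $\Lambda$ and contracting the two virtual indices on each edge with both ends in $\Lambda$. The model is of class (T) if there is a $t$ such that $t_\Lambda\neq0$ for all $\Lambda$ and $h_0\,t_{C_0}=0$, where $h_0$ acts on the physical indices.

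This class contains the parent Hamiltonians of all translation invariant PEPS. We do not require that the tensor network span $\ker h_0$. For example, the PVBS models belong to the class, with $t$ the vacuum vector of a single site.

\smallskip
\noindent{\bf Class (C): commuting idempotents.} The model is of class (C) if there is an idempotent $\Pi_0\in\cA_{C_0}$ with range $\ker h_0$ whose translates $\Pi_x$ commute with each other.

The $\Pi_x$ need not be self-adjoint, and the $h_x$ need not commute. To obtain examples, take any model of commuting projections, such as a quantum double model \cite{Kitaev} or a string-net model \cite{LW}, and apply an arbitrary invertible $n\times n$ matrix at every site to its local ground state spaces. This is also how injective and $G$-injective PEPS arise from their isometric forms \cite{SCP}. Such deformations can drive phase transitions, so neither class is automatically gapped.

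\subsection{Results}

A {\em cup} is either a box, or a difference
\[
\prod_{k=1}^d[\alpha_k,\beta_k]\ \setminus\ \prod_{k=1}^d[\alpha'_k,\beta'_k],\qquad \alpha_k\leq\alpha'_k\leq\beta'_k\leq\beta_k,
\]
in which exactly one of the $2d$ inequalities $\alpha_k\leq\alpha_k'$, $\beta_k'\leq\beta_k$ is an equality. In other words, it is a box with a cavity that is open on one side. If a point at infinity is added to $\mathbb R^d$, then boxes and exteriors of cups are both topological balls.

\begin{defn}\label{def:LTQO}
Let $\nu\geq0$ and $p>0$. The model satisfies {\em LTQO with exponents $(\nu,p)$} if there is a constant $K$ with the following property. Let either $X=Y$ with $Y$ a box, or $X=\bZ^d\setminus Y$ with $Y$ a cup. Then, for all $l\geq1$ and all states $\rho$ that are frustration-free on $X^{(l)}$,
\begin{equation}\label{LTQO}
\big\|(\rho-\omega)|_{\cA_X}\big\|\leq K\,|Y|^\nu\,l^{-p}.
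\end{equation}
If this is required only for $\rho$ in the vacuum sector, we speak of LTQO {\em in the vacuum sector}.
\end{defn}

For boxes the two versions agree, since every state of a finite system extends to a state in the vacuum sector. In that case \eqref{LTQO} is, up to a factor $2$, the familiar bound on $\|P_{X^{(l)}}AP_{X^{(l)}}-\omega(A)P_{X^{(l)}}\|$ for $A\in\cA_X$ with $\|A\|=1$. For exteriors, the first version excludes anyons and the second does not, see Section~\ref{sec:Anyons}.

If the condition of \cite[Section 6.1]{BHNY} holds for all finite sets with one superpolynomially decaying function, then exhausting $X$ by finite sets gives LTQO with $\nu=0$ and every $p$. Another sufficient condition is a bound of weak mixing type,
\[
\big\|(\rho-\omega)|_{\cA_X}\big\|\leq\sum_{x\in X}g\big(d(x,\Lambda^c)\big),
\]
for all finite $X\subset\Lambda$ and all $\rho$ that are frustration-free on $\Lambda$, where $g$ decreases faster than any power. It gives LTQO with $\nu=1$ and every $p$.

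Our main result is the following.

\begin{thm}[LTQO Implies a Bulk Gap]\label{thm:Main}
Let $p>d\nu$, and suppose that one of the following holds:

\noindent(i) the model is of class {\rm(T)} and satisfies LTQO with exponents $(\nu,p)$;

\noindent(ii) the model is of class {\rm(C)} and satisfies LTQO with exponents $(\nu,p)$ in the vacuum sector.

\noindent Then $\ker H=\bC\Omega$, and there is an integer $N$, depending only on $d,R,K,\nu$ and $p$, such that
\begin{equation}\label{gap}
\gamma(\bZ^d)\geq 2^{-d-2}\,\gamma(\Lambda_N)>0 .
\end{equation}
Moreover, for all $L\geq N$ and all local vectors $\psi$,
\begin{equation}\label{coarse}
\sum_{x\in\bZ^d}\|Q_{x+\Lambda_L}\psi\|^2\leq\frac{2^{d+2}}{\gamma(\Lambda_N)}\,L^d\,\braket{\psi}{H\psi}.
\end{equation}
\end{thm}

The right side of \eqref{gap} is positive simply because $H_{\Lambda_N}$ is a matrix. Unlike in a finite-size criterion, there is no threshold that $\gamma(\Lambda_N)$ must exceed. The inequality \eqref{coarse} is what one would get from a lower bound on $\gamma(\Lambda_L)$ uniform in $L$, but it holds whether or not such a bound is true.

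The PVBS models of \cite{BHNY} mark the limits of the theorem.

\begin{prop}[Sharpness]\label{prop:PVBS}
The one-species PVBS model on $\bZ^d$ with parameters $\lambda_1,\ldots,\lambda_d>0$ is of class {\rm(T)}.

\noindent(i) If $\lambda_k\neq1$ for some $k$, it satisfies LTQO with $\nu=1/2$ and every $p$.

\noindent(ii) If $\lambda_k=1$ for all $k$, it satisfies LTQO with $\nu=1/2$ and $p=d/2$.
\end{prop}

The model in (ii) is gapless \cite[Theorem 2.3]{BHNY}. Hence the condition $p>d\nu$ cannot be replaced by $p\geq d\nu$. The models in (i) include those with gapless edge states \cite[Proposition 2.4]{BHNY}, so the conclusion cannot be extended to half-spaces.

\section{Ground States on a Branched Lattice}\label{sec:Splice}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:Main}.

Letting $l\to\infty$ in \eqref{LTQO} for boxes shows that $\omega$ is the only state that is frustration-free on $\bZ^d$. Such states form a face of the state space, so $\omega$ is pure. Hence, for finite $Y$, we have a factorization $\cH=\cH_Y\otimes\cK_Y$ in which $\cA_{Y^c}$ acts irreducibly on $\cK_Y$. We identify $\cB(\cK_Y)$ with the bounded operators on $\cH$ that act trivially on $Y$. For $\rho$ in the vacuum sector, the left side of \eqref{LTQO} is the trace norm distance between two reduced density matrices. These act on $\cH_Y$ if $X=Y$, and, by Kaplansky's density theorem, on $\cK_Y$ if $X=Y^c$.

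We will use Uhlmann's theorem \cite{Uhlmann} in the following form. Here $e$ is a fixed unit vector in $\ell^2$.

\begin{lemma}\label{lem:Uhlmann}
Let $\xi\in\cK\otimes\cK'$ and $\eta\in\cK\otimes\cK''$ be unit vectors in separable Hilbert spaces whose reduced density matrices on $\cK$ differ by at most $\delta$ in trace norm. Then there is an isometry $V:\cK'\to\cK''\otimes\ell^2$ such that $\|(1\otimes V)\xi-\eta\otimes e\|\leq\sqrt\delta$.
\end{lemma}

Indeed, Uhlmann's theorem gives a partial isometry from $\cK'$ to $\cK''\otimes\bC e$ for which the overlap of the two vectors equals the fidelity, and the fidelity is at least $1-\delta/2$ \cite{FvdG}. One extends it to an isometry by mapping its kernel into $\cK''\otimes e^\perp$.

\subsection{The Spliced State}

Fix a box $B=[\alpha,\beta]\times J$, where $J\subset\bZ^{d-1}$ is to be omitted if $d=1$. Fix also integers $b\geq R$ and $\alpha\leq c<\beta$. We write $J_k=J^{(kb)}$ and
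\begin{equation}\label{delta}
\hat B=B^{(5b)},\qquad \delta=K|\hat B|^\nu b^{-p}.
\end{equation}
We will only apply \eqref{LTQO} with $l=b$ and $Y\subset\hat B$, so that its right side is at most $\delta$. Define the sets
\begin{align*}
Z&=[c+1,\beta+2b]\times J_2,\\
D&=[c-3b,c+3b]\times J_4,\\
U&=\big([c-b,\beta+4b]\times J_4\big)\setminus\big([c-b,\beta]\times J\big),
\end{align*}
shown in Figure~\ref{fig:Cup}. The set $U$ is a cup and is disjoint from $B$. The {\em window} $I$ is the set of edges between $\{c\}\times J_2$ and $\{c+1\}\times J_2$.

\begin{figure}[htbp]
\begin{center}
\begin{tikzpicture}[scale=0.4]
\fill[gray!25] (-1,-5) rectangle (11,5);
\fill[white] (-1,-1) rectangle (7,1);
\draw[thick] (-8,-1) rectangle (7,1);
\draw[dashed] (0,-3) rectangle (9,3);
\draw[dotted,thick] (-3,-5) rectangle (3,5);
\draw[line width=2pt] (0,-3) -- (0,3);
\node at (-6,0) {$B$};
\node at (-2,4) {$D$};
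\node at (6,2) {$Z$};
\node at (10,4) {$U$};
\node at (0.7,0) {$I$};
\end{tikzpicture}
\end{center}
\caption{\footnotesize The box $B$ (solid), the region $Z$ (dashed), the window $I$ (bold), its neighborhood $D$ (dotted), and the cup $U$ (shaded), for $d=2$.}
\label{fig:Cup}
\end{figure}

Two geometric facts will be needed. First, $(D^c)^{(b)}$ is the complement of
\[
D_0=[c-2b,c+2b]\times J_3,
\]
and $D_0$ contains both ends of every edge in $I$. Second, $Z\cap(U^c)^{(b)}=[c+1,\beta+b]\times J_1$. Since $R\leq b$, it follows that
\begin{equation}\label{geometry}
C_x\subset(U^c)^{(b)}\ \text{ and }\ C_x\cap Z\neq\emptyset\quad\Longrightarrow\quad C_x\subset[c+1-b,\beta+2b]\times J_2 .
\end{equation}
Such a cube is therefore contained in $Z\cup D_0$, and each of its edges with exactly one end in $Z$ belongs to $I$.

Let $Z'$ be an additional copy of $Z$, which we think of as a second sheet attached to the lattice along the window. Let $S$ be the unitary on $\cH\otimes\cH_{Z'}$ that exchanges $\cH_Z$ and $\cH_{Z'}$, and put
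\[
\iota(A)=S(A\otimes1)S,\qquad A\in\cB(\cH).
\]
Thus $\iota(A)$ acts like $A$, except that it uses $Z'$ in place of $Z$. The enlarged system contains two overlapping copies of $\bZ^d$, and the next proposition provides one vector that is a ground state on a large part of each. This is the only place where the class of the model enters.

\begin{prop}\label{prop:Splice}
If $\delta\leq1$, there is a unit vector $\Psi\in\cH\otimes\cH_{Z'}$ such that
\begin{align}
h_x\Psi&=0\qquad\text{whenever }C_x\subset(D^c)^{(b)},\label{straight}\\
\iota(h_x)\Psi&=0\qquad\text{whenever }C_x\subset(U^c)^{(b)}.\label{crossed}
\end{align}
\end{prop}

\begin{proof}
{\em Class} (C). Let $\Pi$ be the product of the $\Pi_x$ over the finitely many $x$ for which $C_x$ is contained in $(U^c)^{(b)}$ and meets $Z$. For $\xi\in\cH_{Z'}$ put $\Psi=\iota(\Pi)(\Omega\otimes\xi)$.

By \eqref{geometry}, $\iota(\Pi)$ acts only on $Z'$ and $D_0$. It therefore commutes with the $h_x$ in \eqref{straight}, and \eqref{straight} holds. Now let $C_x\subset(U^c)^{(b)}$. If $C_x$ meets $Z$, then $\Pi_x\Pi=\Pi$. If it does not, then $\iota(\Pi_x)=\Pi_x$ fixes $\Omega\otimes\xi$ and commutes with $\iota(\Pi)$. In both cases $\iota(\Pi_x)\Psi=\Psi$, which gives \eqref{crossed}.

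It remains to choose $\xi$ so that $\Psi\neq0$. Write $\Omega=\sum_ie_i\otimes\kappa_i$, with $(e_i)$ an orthonormal basis of $\cH_Z$ and $\kappa_i\in\cK_Z$. Then $\|\Psi\|^2=\sum_i\|\Pi(\xi\otimes\kappa_i)\|^2$. If this vanished for all $\xi$, we would have $\Pi\Omega=0$, whereas $\Pi\Omega=\Omega$.

{\em Class} (T). Let $\Lambda\supset\hat B$ be a box. Place $t$ at every site of $\Lambda$ and of $Z'$. Contract all edges inside $Z'$, and all edges inside $\Lambda$ except those of $I$. For each edge of $I$, contract the virtual index at its left end $(c,y)$ with the corresponding index at the copy of $(c+1,y)$ in $Z'$. Leave all other indices open, and call the resulting tensor $t'$.

We claim that $t'\neq0$. Consider the network on $\Lambda$ alone, with the edges of $I$ left uncontracted. Fix the values $s$ of its physical indices and of its virtual indices at the boundary of $\Lambda$. What remains is a square matrix $M_s$, with rows labeled by the indices at the left ends of $I$ and columns by those at the right ends. The traces of the $M_s$ are the components of $t_\Lambda\neq0$. So some $M_s$ is not nilpotent, and $M_s^2\neq0$. Now $M_s^2$ is a network made of two copies of $\Lambda$, in which the right ends of $I$ in the first copy are joined to the left ends in the second. The second copy, together with the part $Z$ of the first, is exactly $t'$. Thus $M_s^2$ depends linearly on $t'$, and the claim follows.

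Fix the open virtual indices of $t'$ so as to obtain a non-zero vector in $\cH_\Lambda\otimes\cH_{Z'}$. If $C_x\subset\Lambda$ contains no edge of $I$, then all its edges are contracted, and $h_xt_{C_x}=0$ implies that $h_x$ annihilates this vector. This covers the cubes in \eqref{straight}, and those in \eqref{crossed} that do not meet $Z$. For a cube in \eqref{crossed} that meets $Z$, replace its sites in $Z$ by their copies in $Z'$. By \eqref{geometry}, all its edges are then contracted in $t'$, so $\iota(h_x)$ annihilates the vector. We normalize and take a weak-$*$ limit point as $\Lambda\uparrow\bZ^d$. This gives a state $\sigma$ on $\cA\otimes\cA_{Z'}$ that vanishes on all the positive operators appearing in \eqref{straight} and \eqref{crossed}.

Finally we pass from $\sigma$ to a vector in $\cH\otimes\cH_{Z'}$. The restriction of $\sigma$ to $\cA$ is frustration-free on $(D^c)^{(b)}$. Since LTQO is assumed for all states in case (i), we have $\|(\sigma-\omega)|_{\cA_{D^c}}\|\leq\delta\leq1$. Let $z$ be the central projection in the bidual $\cA_{D^c}^{**}$ that supports the irreducible representation on $\cK_D$, so that $z\cA_{D^c}^{**}\cong\cB(\cK_D)$. Since $\omega(z)=1$, we get $\sigma(z)\geq1/2$. The algebra $\cA\otimes\cA_{Z'}$ is the tensor product of $\cA_{D^c}$ with a matrix algebra, so $z$ is central in its bidual as well. The functional $\sigma(z\,\cdot\,)$ is therefore positive, non-zero, dominated by $\sigma$, and given by a trace class operator on $\cK_D\otimes\cH_D\otimes\cH_{Z'}=\cH\otimes\cH_{Z'}$. Any normalized eigenvector of this operator with non-zero eigenvalue satisfies \eqref{straight} and \eqref{crossed}.
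\end{proof}

\subsection{The Extension Channel}

The construction of $\Psi$ involves a normalization over which we have no control. LTQO makes this irrelevant: it implies that $\Psi$ can be produced from $\Omega$, up to a small error, by an isometry that acts only on $D$. From here on we use LTQO only in the vacuum sector.

\begin{prop}\label{prop:Channel}
If $\delta\leq1$, there is a unital completely positive map on $\cA_{D\cup Z}$ whose extension $E$ to $\cB(\cH)$, by the identity on $\cB(\cK_{D\cup Z})$, has the following properties.

\noindent(i) $E(\cA_X)\subset\cA_{(X\setminus Z)\cup D}$ for every finite $X$.

\noindent(ii) $|\braket{\Omega}{E(A)\Omega}-\braket{\Omega}{A\Omega}|\leq3\sqrt\delta\,\|A\|$ for every $A\in\cB(\cK_U)$.
\end{prop}

\begin{proof}
By \eqref{straight} and LTQO for the exterior of $D$, the reduced density matrices of $\Psi$ and $\Omega$ on $\cK_D$ differ by at most $\delta$. Lemma~\ref{lem:Uhlmann} gives an isometry $V:\cH_D\to\cH_D\otimes\cH_{Z'}\otimes\ell^2$ with $\|V\Omega-\Psi\otimes e\|\leq\sqrt\delta$. Define
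\[
E(A)=V^*\big(\iota(A)\otimes1\big)V .
\]
Since $\iota$ involves only $Z$, and $V$ only $D$, this map has the stated form. If $A\in\cA_X$, then $\iota(A)$ acts on $X\setminus Z$ and $Z'$, which gives (i).

The number $\braket{\Omega}{E(A)\Omega}$ differs from $\braket{\Psi}{\iota(A)\Psi}$ by at most $2\sqrt\delta\,\|A\|$. The state $A\mapsto\braket{\Psi}{\iota(A)\Psi}$ is in the vacuum sector, and by \eqref{crossed} it is frustration-free on $(U^c)^{(b)}$. By LTQO for the exterior of $U$, it differs from the vacuum on $\cB(\cK_U)$ by at most $\delta\leq\sqrt\delta$. This proves (ii).
\end{proof}

In the Schr\"odinger picture, $E$ discards the spins in $Z$ and rebuilds them from those near the window. The result is the vacuum everywhere except on $U$.

\section{Lower Bounds for the Spectral Gap}\label{sec:LowerBound}

\subsection{Angles Between Ground State Spaces}

We keep $B$, $b$ and $\delta$ as in \eqref{delta}. For $s\in\bZ$ let
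\[
P_s^-=P_{\hat B\cap\{x_1\leq s\}},\qquad P_s^+=P_{\hat B\cap\{x_1>s\}} .
\]
The projections $P_s^-$ decrease with $s$, the $P_s^+$ increase with $s$, and $P_s^-$ commutes with $P_{s'}^+$ for $s\leq s'$. The next estimate compares ground states on two overlapping parts of $\hat B$ with ground states on the smaller box $B$. The margin between $B$ and $\hat B$ is what keeps the edge states out of the argument.

\begin{prop}\label{prop:Angle}
Let $\alpha\leq c<\beta$. If $\chi\in\cH$ satisfies $P^-_{c+5b}\chi=\chi$, then
\begin{equation}\label{angle}
\|Q_B\chi\|\leq2\,\|(1-P^+_{c-5b})\chi\|+5\,\delta^{1/4}\|\chi\| .
\end{equation}
\end{prop}

\begin{proof}
We may assume $\delta\leq1$, since otherwise there is nothing to prove. Let $E$ be the map of Proposition~\ref{prop:Channel} and put $F=E(Q_B)$, so that $0\leq F\leq1$. We show that $F$ nearly vanishes on ground states of the left part, and nearly agrees with $Q_B$ on ground states of the right part. Define the boxes
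\[
Y_-=[\alpha-3b,c+3b]\times J_4,\qquad Y_+=[c-3b,\beta+4b]\times J_4 .
\]
Then $Y_-^{(b)}\subset\hat B\cap\{x_1\leq c+5b\}$ and $Y_+^{(b)}\subset\hat B\cap\{x_1>c-5b\}$.

By Proposition~\ref{prop:Channel}(i), $F\in\cA_{Y_-}$. Since $B\cap U=\emptyset$ and $Q_B\Omega=0$, part (ii) gives $\omega(F)\leq3\sqrt\delta$. LTQO for the box $Y_-$ now yields
\begin{equation}\label{left}
\braket{\chi}{F\chi}\leq(3\sqrt\delta+\delta)\|\chi\|^2\leq4\sqrt\delta\,\|\chi\|^2 .
\end{equation}

Next we claim that every $\phi\in\cH$ with $P^+_{c-5b}\phi=\phi$ satisfies
\begin{equation}\label{right}
\big|\braket{\phi}{F\phi}-\braket{\phi}{Q_B\phi}\big|\leq7\sqrt\delta\,\|\phi\|^2 .
\end{equation}
Let $\|\phi\|=1$. By LTQO for the box $Y_+$ and Lemma~\ref{lem:Uhlmann}, there is an isometry $W:\cK_{Y_+}\to\cK_{Y_+}\otimes\ell^2$ with $\|W\Omega-\phi\otimes e\|\leq\sqrt\delta$. Put $G(A)=W^*(A\otimes1)W$. Then
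\begin{equation}\label{Gmap}
\big|\braket{\phi}{A\phi}-\braket{\Omega}{G(A)\Omega}\big|\leq2\sqrt\delta\,\|A\|,\qquad A\in\cB(\cH).
\end{equation}
The box $Y_+$ contains $D$, $Z$ and $U$. So $E$ and $G$ act on different factors of $\cB(\cH)=\cA_{Y_+}\otimes\cB(\cK_{Y_+})$, and
\[
G(F)=E\big(G(Q_B)\big).
\]
Moreover, $G(Q_B)$ acts trivially on $U$, because $Q_B$ and $W$ do. Proposition~\ref{prop:Channel}(ii) therefore shows that the vacuum expectations of $G(F)$ and $G(Q_B)$ differ by at most $3\sqrt\delta$. Together with \eqref{Gmap} for $A=F$ and $A=Q_B$, this proves \eqref{right}.

We apply \eqref{right} to $\phi=P^+_{c-5b}\chi$ and use \eqref{left}:
\[
\|Q_B\phi\|\leq\|F^{1/2}\phi\|+\sqrt7\,\delta^{1/4}\|\chi\|\leq\|\chi-\phi\|+(2+\sqrt7)\,\delta^{1/4}\|\chi\| .
\]
Since $\|Q_B\chi\|\leq\|Q_B\phi\|+\|\chi-\phi\|$, we obtain \eqref{angle}.
\end{proof}

Because of the factor $2$, the estimate \eqref{angle} cannot be iterated over many scales. We improve it by choosing the best of many positions for the window. Averaging over the position of a cut is a device of \cite{BCC,KL}.

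\begin{prop}\label{prop:Halving}
Let $B$ be a box with $\ell$ sites in some coordinate direction, and let $b\geq R$ and $m\geq1$ be integers with $20mb\leq\ell$. There are boxes $B_1,B_2\subset\hat B$ such that, for all $\psi\in\cH$,
\begin{equation}\label{halving}
\|Q_B\psi\|\leq\Big(\|Q_{B_1}\psi\|^2+\|Q_{B_2}\psi\|^2\Big)^{1/2}+\Big(\frac4{\sqrt m}+5\delta^{1/4}\Big)\|Q_{\hat B}\psi\| .
\end{equation}
The boxes $B_1,B_2$ have at most $\ell/2+16mb$ sites in the given direction, agree with $\hat B$ in the other directions, and move with $B$ under translations.
\end{prop}

\begin{proof}
We may take the direction to be the first one, so that $\ell=\beta-\alpha+1$. Let $s_j=\alpha+\lfloor\ell/2\rfloor+10bj$ for $j=0,\ldots,m$, and
\[
B_1=\hat B\cap\{x_1\leq s_m\},\qquad B_2=\hat B\cap\{x_1>s_0\}.
\]
These boxes have the stated dimensions. Replacing $\psi$ by $Q_{\hat B}\psi$ changes no term of \eqref{halving}, so it suffices to prove it with $\|\psi\|$ in place of $\|Q_{\hat B}\psi\|$.

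For $j=1,\ldots,m$ define
\[
\Delta_j^-=P^-_{s_{j-1}}-P^-_{s_j},\qquad\Delta_j^+=P^+_{s_j}-P^+_{s_{j-1}} .
\]
The $\Delta_j^-$ are mutually orthogonal projections, and so are the $\Delta_j^+$. Hence there is a $j$ with $\|\Delta_j^-\psi\|^2+\|\Delta_j^+\psi\|^2\leq2\|\psi\|^2/m$, and therefore
\begin{equation}\label{pigeon}
\|\Delta_j^-\psi\|+\|\Delta_j^+\psi\|\leq\frac{2}{\sqrt m}\|\psi\| .
\end{equation}
For this $j$ put $\chi=P^+_{s_j}P^-_{s_j}\psi$. The two projections commute, so $P^-_{s_j}\chi=\chi$ and
\begin{equation}\label{union}
\|\psi-\chi\|^2\leq\|(1-P^-_{s_j})\psi\|^2+\|(1-P^+_{s_j})\psi\|^2\leq\|Q_{B_1}\psi\|^2+\|Q_{B_2}\psi\|^2 .
\end{equation}
Since $\Delta_j^+$ commutes with $P^-_{s_{j-1}}$, we also have
\[
(1-P^+_{s_{j-1}})\chi=\Delta_j^+P^-_{s_j}\psi=P^-_{s_{j-1}}\Delta_j^+\psi-\Delta_j^+\Delta_j^-\psi .
\]
By \eqref{pigeon}, the norm of this vector is at most $2\|\psi\|/\sqrt m$. The integer $c=s_j-5b$ satisfies $\alpha\leq c<\beta$ and $c-5b=s_{j-1}$. Proposition~\ref{prop:Angle} thus gives
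\[
\|Q_B\chi\|\leq\Big(\frac4{\sqrt m}+5\delta^{1/4}\Big)\|\psi\| .
\]
Combining this with \eqref{union} and $\|Q_B\psi\|\leq\|\psi-\chi\|+\|Q_B\chi\|$ completes the proof.
\end{proof}

\subsection{The Gap in the Bulk}

The error term in \eqref{halving} involves a box larger than $B$, so an induction on the size of the box is not available. Instead we bound all scales at once, for a fixed local vector.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $\psi=A\Omega$, with $A$ supported in a cube $Y$ of side $r$, and define $a(L)\geq0$ by
\[
a(L)^2=L^{-d}\sum_{x\in\bZ^d}\|Q_{x+\Lambda_L}\psi\|^2 .
\]
Only the translates that meet $Y$ contribute. Hence $a(L)^2\leq(1+r/L)^d\|\psi\|^2$, and $a$ is a bounded function.

{\em Step 1: a recursion.} Since $p>d\nu$, we can fix $\theta\in(0,1)$ with $\theta p>d\nu$. For given $L$ let
\[
b=\lceil L^\theta\rceil,\qquad m=\lceil L^{(1-\theta)/2}\rceil,\qquad L'=\lfloor L/2\rfloor+31dmb,
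\]
\[
\eta=\frac4{\sqrt m}+5\big(K(2L)^{d\nu}b^{-p}\big)^{1/4}.
\]
Take $L$ so large that $b\geq R$, $20mb\leq L$ and $10db\leq L$.

Apply Proposition~\ref{prop:Halving} to $\Lambda=x+\Lambda_L$ in the first direction, then to the two resulting boxes in the second direction, and so on. Each box that is split has between $L$ and $L+10db$ sites in the direction of the splitting. All boxes that occur, including the enlarged ones, lie in $\Lambda^{(5db)}$, which is a cube of side at most $2L$. So the coefficient of the last term in \eqref{halving} is always at most $\eta$. After $d$ rounds we have $2^d$ boxes $B_i$, whose sides are at most
\[
\tfrac12(L+10db)+16mb+10db\leq L/2+31dmb,
\]
and hence at most $L'$. By Minkowski's inequality, round $k$ contributes an error of at most $2^{(k-1)/2}\eta\,\|Q_{\Lambda^{(5db)}}\psi\|$. Therefore
\[
\|Q_\Lambda\psi\|\leq\Big(\sum_{i=1}^{2^d}\|Q_{B_i}\psi\|^2\Big)^{1/2}+2^d\eta\,\|Q_{\Lambda^{(5db)}}\psi\| .
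\]
We enlarge each $B_i$ to a cube of side $L'$, and $\Lambda^{(5db)}$ to a cube of side $2L$, in a way that commutes with translations. Taking the $\ell^2$ norm in $x$ then gives
\begin{equation}\label{recursion}
a(L)\leq(2L'/L)^{d/2}\,a(L')+2^{3d/2}\eta\,a(2L).
\end{equation}

{\em Step 2: solving the recursion.} Both $mb/L$ and $\eta$ are bounded by a constant times a negative power of $L$. Hence there are $\kappa>0$, $K_1$ and $L_0$, depending only on $d,R,K,\nu,p$, such that for all $L\geq L_0$ the inequality \eqref{recursion} holds and
\[
L/2\leq L'\leq2L/3,\qquad(2L'/L)^{d/2}-1+2^{3d/2}\eta\leq K_1L^{-\kappa}.
\]
Increasing $L_0$, we may also assume that $K_1L_0^{-\kappa}\sum_{j\geq0}(2/3)^{\kappa j}\leq1/2$. Put
\[
N=2L_0,\qquad M=\sup_{L\geq L_0}a(L)<\infty .
\]
For $L>N$ we have $L'\geq L_0$, and \eqref{recursion} gives $a(L)\leq a(L')+K_1L^{-\kappa}M$. We iterate this until the side falls into $[L_0,N]$. The sides decrease by a factor of at least $3/2$ at each step, so the accumulated error is at most $M/2$. For $L_0\leq L\leq N$, monotonicity of the projections $Q$ gives $a(L)^2\leq2^da(N)^2$. We conclude that $M\leq2^{d/2}a(N)+M/2$, that is,
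\begin{equation}\label{Mbound}
M^2\leq2^{d+2}a(N)^2 .
\end{equation}
Now $\gamma(\Lambda_N)\,Q_{x+\Lambda_N}\leq H_{x+\Lambda_N}$, and each $h_y$ occurs in at most $N^d$ of these Hamiltonians. Hence
\begin{equation}\label{base}
\gamma(\Lambda_N)\,a(N)^2\leq\braket{\psi}{H\psi}.
\end{equation}
Together, \eqref{Mbound} and \eqref{base} prove \eqref{coarse}.

{\em Step 3: the limit of large scales.} Suppose that $\psi\perp\Omega$, that is, $\omega(A)=0$, and fix $l\geq1$. If $x+\Lambda_L$ contains $Y^{(l)}$, then LTQO for the box $Y$ gives
\[
\|P_{x+\Lambda_L}\psi\|\leq\|P_{Y^{(l)}}AP_{Y^{(l)}}\|\leq2K\|A\|\,|Y|^\nu l^{-p}.
\]
Here we used that the norm of an operator is at most twice its numerical radius. For large $L$ there are $(L-r-2l+1)^d$ such translates. Letting first $L\to\infty$ and then $l\to\infty$, we find $M^2\geq\|\psi\|^2$. By \eqref{Mbound} and \eqref{base},
\[
\braket{\psi}{H\psi}\geq2^{-d-2}\gamma(\Lambda_N)\|\psi\|^2
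\]
for all local vectors $\psi\perp\Omega$. Since the local vectors are a core for $H$ and $H\Omega=0$, this proves $\ker H=\bC\Omega$ and \eqref{gap}.
\end{proof}

\section{Critical Models, Edge States and Anyons}\label{sec:Examples}

\subsection{The PVBS Models}

The one-species PVBS model has $n=2$ and $R=1$. Its interaction $h_0$ is the sum over $k=1,\ldots,d$ of the orthogonal projections onto the span of $|1,1\rangle$ and $|0,1\rangle-\lambda_k|1,0\rangle$, acting on the edge from $0$ to $e_k$. The state $\omega$ is the product vacuum. Let $n_x$ be the occupation number at $x$, and $\lambda^x=\prod_k\lambda_k^{x_k}$.

By \cite[Proposition 2.1]{BHNY}, the common kernel of the projections on all edges of a finite connected set $\Lambda$ is spanned by the vacuum and by a one-particle state with amplitudes proportional to $\lambda^x$. Hence any state $\rho$ that vanishes on these projections satisfies
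\begin{equation}\label{density}
\rho(n_x)\leq\lambda^{2x}\Big/\sum_{y\in\Lambda}\lambda^{2y},\qquad x\in\Lambda .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:PVBS}]
The tensor $t=|0\rangle$, with trivial virtual indices, shows that the model is of class (T). The restriction of $\omega$ to any finite set is pure, and $\rho$ finds a finite subset of $X$ empty with probability at least $1-\sum_{x\in X}\rho(n_x)$. Therefore
\begin{equation}\label{vacuumdistance}
\big\|(\rho-\omega)|_{\cA_X}\big\|\leq2\Big(\sum_{x\in X}\rho(n_x)\Big)^{1/2}.
\end{equation}
Let $X$ and $Y$ be as in Definition~\ref{def:LTQO}, and let $\rho$ be frustration-free on $X^{(l)}$.

(i) Put $\mu=\max_k\max(\lambda_k,\lambda_k^{-1})>1$. For $x\in X$, let $r_x\geq l+1$ be the distance from $x$ to the complement of $X^{(l)}$. Applying \eqref{density} to the cube of radius $r_x-2$ centered at $x$, or to arbitrarily large cubes if $r_x=\infty$, gives $\rho(n_x)\leq\mu^{-2(r_x-2)}$. If $X=Y$, the sum in \eqref{vacuumdistance} is at most $|Y|\mu^{-2(l-1)}$. If $X=Y^c$, the complement of $X^{(l)}$ is contained in $Y$, and the sum is at most $|Y|\sum_{z:\,|z|>l}\mu^{-2(|z|-2)}$. Both bounds are $|Y|$ times an exponentially small function of $l$.

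(ii) If $X=Y$, we apply \eqref{density} to $\Lambda=X^{(l-1)}$, which has at least $l^d$ sites. The right side of \eqref{vacuumdistance} is then at most $2|Y|^{1/2}l^{-d/2}$. If $X=Y^c$, every site of $X$ lies in arbitrarily large connected subsets of $X$, and \eqref{density} gives $\rho(n_x)=0$.
\end{proof}

\subsection{The Vacuum Sector}\label{sec:Anyons}

The toric code \cite{Kitaev} illustrates why case (ii) of the theorem restricts LTQO to the vacuum sector. We group the qubits in pairs, so that there is one star and one plaquette operator per site. A state with a single anyon deep inside a cup $Y$ is frustration-free on $X^{(l)}$, $X=Y^c$, and it is detected by a loop operator around $Y$. So \eqref{LTQO} fails for general states.

In the vacuum sector, however, \eqref{LTQO} holds with zero error once $l$ exceeds a fixed constant. For boxes this is the standard property of \cite{BHM}. For $X=Y^c$, let $T$ be a finite product of Pauli matrices supported in $X$. If $T$ anticommutes with a star or plaquette operator, then $\rho(T)=0=\omega(T)$. Otherwise $T$ is a multiple of a finite product of stars and plaquettes. Since $Y$ is connected and $T$ acts trivially on it, this product contains either all or none of the stars of $Y$, and likewise for the plaquettes. In the state $\rho$, the product of the stars of $Y$ has the same expectation as the product of all stars in any large box. The latter is a loop operator on the boundary of the box, and its expectation tends to $1$ because $\rho$ agrees with $\omega$ at infinity. The same holds for the plaquettes, and so $\rho(T)=\omega(T)$.

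Thus the hypotheses of case (ii) are compatible with intrinsic topological order. The theorem shows that a deformation of such a model by on-site operators, however strong, remains gapped as long as it satisfies \eqref{LTQO} in the vacuum sector with $p>d\nu$.

\section{Discussion}\label{sec:Discussion}

\subsection{Stability}

The stability proofs of \cite{MZ,NSY} transform a perturbation into a sum of terms that annihilate local ground state spaces. They then use the lower bound on the gaps of finite systems to show that this sum is bounded relative to $H$. Theorem~\ref{thm:Main} provides such a relative bound directly. Let $W_{x,L}\in\cA_{x+\Lambda_L}$, $L\geq N$, be self-adjoint, with $W_{x,L}P_{x+\Lambda_L}=0$ and $\|W_{x,L}\|\leq w(L)$. Then $|\braket{\psi}{W_{x,L}\psi}|\leq w(L)\|Q_{x+\Lambda_L}\psi\|^2$, and \eqref{coarse} gives, for all local vectors $\psi$,
\[
\sum_{L\geq N}\sum_{x\in\bZ^d}\big|\braket{\psi}{W_{x,L}\psi}\big|\leq\frac{2^{d+2}}{\gamma(\Lambda_N)}\Big(\sum_{L\geq N}L^dw(L)\Big)\braket{\psi}{H\psi}.
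\]
We therefore expect that, for our two classes, sufficiently fast decay in \eqref{LTQO} is the only hypothesis needed for stability. We have not reworked the remaining steps of \cite{NSY} with this bound in place, and do not claim stability as a theorem.

\subsection{The Role of the Hypotheses}

Translation invariance of the interaction was needed only in \eqref{base}. For site-dependent interactions, tensors or idempotents, the same proof gives \eqref{gap} with $\inf_x\gamma(x+\Lambda_N)$ in place of $\gamma(\Lambda_N)$. The classes (T) and (C) were needed only in Proposition~\ref{prop:Splice}. The theorem therefore holds for any frustration-free model that satisfies LTQO in the vacuum sector with $p>d\nu$ and for which the vectors of that proposition exist.

Two questions remain open. We do not know whether such vectors exist for every translation invariant frustration-free model with LTQO. Nor do we know whether LTQO for cubes alone, as assumed in \cite{MZ,NSY}, implies the gap. The condition on exteriors enters our proof only in Section~\ref{sec:Splice}, where it guarantees that cutting the network along the window leaves no trace far from the cut.

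\end{document}
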